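\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amssymb,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\e}{\varepsilon}
\newcommand{\Hn}{\mathcal H^{n-1}}
\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\PP}{\mathcal P}
\newcommand{\MM}{\mathcal M}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}

\title[Stability of unilateral problems in linearized elasticity]{Stability of unilateral free-discontinuity problems for linearized elasticity in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
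We prove that unilateral minimality for Griffith energies with $p$-growth in the symmetrized gradient, $1<p<\infty$, is stable under convergence of the cracks and of the boundary data. The result holds in every dimension, with no topological restriction on the cracks, and yields the existence of quasi-static crack growth in three-dimensional linearized elasticity. It rests on a piecewise Korn inequality, which we establish in every dimension and with the optimal exponent.
\end{abstract}
\maketitle
{\small\tableofcontents}

\section{Introduction}
Fix $n\ge2$, $1<p<\infty$, and a bounded open set $\Om\subset\R^n$ with Lipschitz boundary. Let $g$ be a boundary displacement of class $W^{1,p}$, and let $f(x,\xi)$ be an energy density with $p$-growth, defined on symmetric matrices. We deal with pairs $(u,K)$ formed by a rectifiable set $K\subset\overline\Om$ and a displacement $u:\Om\to\R^n$ which may jump, or detach from $g$, only along $K$. Denoting by $e(u)$ the symmetrized gradient, we call such a pair a unilateral minimum if
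\begin{equation}\label{intro}
\int_\Om f(x,e(u))\,dx+\Hn(K)\le\int_\Om f(x,e(v))\,dx+\Hn(H)
\end{equation}
for all pairs $(v,H)$ of the same kind with $H\supset K$.

The question is whether \eqref{intro} survives a passage to the limit. Suppose that $(u_h,K_h)$ satisfies \eqref{intro} with datum $g_h$, that $g_h\to g$, and that the cracks $K_h$ have bounded area. One wants a limit pair $(u,K)$ satisfying \eqref{intro} with datum $g$, together with the convergence of the strains. This is the central step in the construction, by time discretization, of the quasi-static evolutions of Francfort and Marigo \cite{FM}.

The first answers concerned planar cracks with a bounded number of connected components, converging in the Hausdorff metric. Dal Maso and Toader \cite{DT} treated the Dirichlet integral, and Chambolle \cite{Ch} quadratic linearized elasticity. Ebobisse and Ponsiglione \cite{EP}, whose theorem is our starting point, treated scalar, strictly convex $C^1$ densities for every $p$. For energies which control the full gradient, the restrictions on dimension and topology were removed by the jump transfer of Francfort and Larsen \cite{FL}. This was extended to quasiconvex densities in \cite{DFT} and to varying densities in \cite{GP}. When only $e(u)$ is controlled, the best result known to us is that of Friedrich and Solombrino \cite{FS}. It allows arbitrary cracks, but requires $n=2$ and a quadratic density; the extension to higher dimensions is conjectured there.

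We prove stability for every $n$, every $p$, and every symmetric quasiconvex density (Theorem \ref{stab}). For planar cracks as in \cite{EP}, the limit crack is the Hausdorff limit (Corollary \ref{haus}). We then obtain quasi-static evolutions in every dimension (Theorem \ref{evol}). As in \cite{FL,DFT,GP,FS}, cracks are rectifiable sets, which we do not show to be closed, and the competitors $H$ are unrestricted. The variant of \cite{EP} in which $H$ is also required to have at most $m$ components is not considered.

The obstacle is that jump transfer uses the coarea formula, hence a bound on $\nabla u_h$, while Korn's inequality degenerates in a cracked body. We show that after adding cuts of arbitrarily small area, and subtracting a rigid motion on each resulting piece, $\nabla u$ is controlled in $L^p$ by $e(u)$ in $L^p$ (Theorem \ref{pk}). Such a piecewise Korn inequality was proved in the plane by Friedrich \cite{F1}, with $e(u)\in L^2$ and $\nabla u$ estimated in $L^q$, $q<2$. A planar version with small cuts and $q=1$ is in \cite{FS}. The critical exponent was left open even for $n=2$ \cite[Remark 2.2]{F1}; for planar almost-minimizers see \cite{LLL}.

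The planar proofs rely on a decomposition into John domains \cite{F2}. We ask instead that each piece satisfy a Sobolev--Poincar\'e inequality and an upper density bound on its boundary. Such pieces are produced by a finite minimization problem, and they turn out to have uniformly bounded Korn constants (Section 3). Cutting along small interfaces is familiar from graph clustering \cite{KVV}, and deducing isoperimetric properties from minimality from \cite{DS}. The Korn estimate combines the inequality for small jump sets of \cite{CCS} with a level-set argument in the spirit of \cite{CP}. Once it is available, Section 4 follows the scheme of \cite{FL,DFT}.

\section{Notation and preliminaries}
We set $n':=n/(n-1)$. Inclusions and equalities between cracks or jump sets are meant up to $\Hn$-null sets. If $B$ is a ball or a cube, $tB$ is its concentric dilation. A \emph{rigid motion} is an affine map with skew-symmetric gradient. We often use the following elementary fact: if an affine map is bounded by $t$ on a subset of measure at least $\delta$ of a fixed ball, then its coefficients are bounded by $C_\delta t$.

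\subsection{Function spaces}
In this subsection $U$ is a bounded open set with Lipschitz boundary. For the spaces $SBV^p(U)$, $GSBV^p(U)$ and $GSBD^p(U)$ we refer to \cite{AFP,DFT,DM}. Their elements have a rectifiable jump set $J_u$ with $\Hn(J_u)<\infty$, and $\nabla u\in L^p$ (in the last case, only $e(u)\in L^p$). A sequence is \emph{bounded in $GSBD^p$} if $\|e(u_h)\|_p+\Hn(J_{u_h})$ is bounded. We write $z_h\wto z$ in $SBV^p$ if $z_h\to z$ in $L^1$ and $\|z_h\|_\infty+\|\nabla z_h\|_p+\Hn(J_{z_h})$ is bounded. For $z,z'\in SBV^p$,
\begin{equation}\label{generic}
J_{z+cz'}=J_z\cup J_{z'}\quad\text{for all but countably many }c\in\R,
\end{equation}
because the parts of $J_z\cup J_{z'}$ on which the jumps cancel are disjoint for different $c$.

By Ambrosio's theorem, if $\|w_h\|_1+\|\nabla w_h\|_p+\Hn(J_{w_h})$ is bounded, then a subsequence converges in measure to some $w\in GSBV^p$. The gradients converge weakly, and the area of the jump set is lower semicontinuous in every open set.

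A \emph{Caccioppoli partition} $\PP=(P_j)$ of $U$ is a countable partition with $\sum_j\Per(P_j)<\infty$. We put $\partial\PP:=U\cap\bigcup_j\partial^*P_j$. Then $\Hn$-a.e.\ point of $U$ is either a density point of one piece or lies on the reduced boundary of exactly two. A sequence of partitions with bounded total perimeter, ordered by volume, has a subsequence converging piece by piece in $L^1$ to a Caccioppoli partition \cite[Theorems 4.17 and 4.19]{AFP}. Null pieces are discarded.

We need two further known results.

\begin{theorem}[{\cite[Theorem 1.1]{CCS}}]\label{ccs}
Let $Q$ be a cube of side $\rho$ and let $u\in GSBD^p(Q)$. There are $\omega\subset Q$ and a rigid motion $a$ such that, with $c=c(n,p)$,
\[
|\omega|\le c\,\Hn(J_u)^{n'},\qquad
\rho^{-1}\|u-a\|_{L^p(Q\setminus\omega)}+\|\nabla u-\nabla a\|_{L^p(Q\setminus\omega)}\le c\|e(u)\|_{L^p(Q)}.
\]
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{CC1}}]\label{dens}
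For every $u\in GSBD^p(U)$ there are $u_k\in SBV^p(U;\R^n)$, with $J_{u_k}$ relatively closed and $u_k\in W^{1,\infty}(U\setminus J_{u_k};\R^n)$, such that $u_k\to u$ in measure, $e(u_k)\to e(u)$ in $L^p$, and $\Hn(J_{u_k}\triangle J_u)\to0$.
\end{theorem}

\subsection{The minimization problem}
Let $f:\Om\times\R^{n\times n}_{\rm sym}\to\R$ be a Carath\'eodory function. We assume that, for some $\alpha,\beta,\gamma>0$ and a.e.\ $x$,
\begin{gather}
\alpha|\xi|^p\le f(x,\xi)\le\beta|\xi|^p+\gamma,\label{f1}\\
F\mapsto f\big(x,\tfrac12(F+F^T)\big)\text{ is quasiconvex.}\label{f2}
\end{gather}
Fix an open ball $\Om'\supset\overline\Om$ and put $D:=\Om'\setminus\overline\Om$. For $g\in W^{1,p}(\Om';\R^n)$ let
\[
\A(g):=\{u\in GSBD^p(\Om'):u=g\text{ a.e.\ in }D\}.
\]
A \emph{crack} is a countably $(n-1)$-rectifiable Borel set $K\subset\overline\Om$ with $\Hn(K)<\infty$. We set
\[
\W(u):=\int_\Om f(x,e(u))\,dx,\qquad E(u,K):=\W(u)+\Hn(K).
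\]

\begin{definition}
A pair $(u,K)$, with $u\in\A(g)$ and $K$ a crack containing $J_u$, is a unilateral minimum relative to $g$ if
\begin{equation}\label{um}
\W(u)\le\W(v)+\Hn(J_v\setminus K)\qquad\text{for every }v\in\A(g).
\end{equation}
\end{definition}
This is \eqref{intro}, since the best choice of $H$ is $K\cup J_v$. A traction-free part $\partial_N\Om$ of the boundary is accounted for by including it in all cracks. By Lemma \ref{att}(c) below, the inclusion passes to the limit.

\begin{theorem}[{\cite[Theorems 1.1 and 1.2]{CC2}}]\label{cc}
Let $(u_h)$ be bounded in $GSBD^p(\Om')$.

{\rm(a)} Along a subsequence, there are a Caccioppoli partition $(S_i)$, rigid motions $b_i^h$, and $u\in GSBD^p(\Om')$ such that $u_h-b_i^h\to u$ a.e.\ in $S_i$, $|b_i^h-b_k^h|\to\infty$ a.e.\ for $i\ne k$, and $e(u_h)\wto e(u)$ in $L^p$.

{\rm(b)} If $e(u_h)\wto\xi$ in $L^p$, then $\int_\Om f(x,\xi)\,dx\le\liminf_h\W(u_h)$.
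\end{theorem}
Part (b) is \cite[Theorem 1.2]{CC2} with an arbitrarily small constant surface density. We also recall the scalar jump transfer theorem.

\begin{theorem}[{\cite[Theorem 2.1]{FL}}]\label{jt}
Let $z_h\wto z$ in $SBV^p(\Om')$ with $J_{z_h}\subset\overline\Om$, and let $\phi\in SBV^p(\Om')$. Along a subsequence, there are $\phi_h\in SBV^p(\Om')$ such that $\phi_h=\phi$ in $D$, $\nabla\phi_h\to\nabla\phi$ strongly in $L^p$, and
\[
\Hn\big((J_{\phi_h}\setminus J_{z_h})\setminus(J_\phi\setminus J_z)\big)\to0.
\]
\end{theorem}
Applying it to each component, we see that it holds for vector-valued $\phi$ as well.

\subsection{Convergence of cracks}
Hausdorff convergence is unsuitable for general cracks, since it is affected by the addition of finitely many points. We use a variant of the $\sigma^p$-convergence of \cite{DFT} which, like the $\sigma$-convergence of \cite{GP}, disregards errors of small area. All sequences of cracks are assumed to have bounded area.

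\begin{definition}
A crack $\Gamma$ is attainable for $(K_h)$ if for every $\e>0$ there are scalar functions $z_h\wto z$ in $SBV^p(\Om')$ with
\[
J_{z_h}\subset\overline\Om,\qquad\limsup_h\Hn(J_{z_h}\setminus K_h)\le\e,\qquad\Hn(\Gamma\setminus J_z)\le\e.
\]
We write $K_h\leadsto K$ if $K$ is attainable for $(K_h)$ and contains every crack which is attainable for some subsequence.
\end{definition}

\begin{lemma}\label{att}
{\rm(a)} Let $\Gamma$ be attainable, and let $H$ be a closed set or a crack. Then $\Hn(\Gamma\setminus H)\le\liminf_h\Hn(K_h\setminus H)$.

{\rm(b)} A countable union of attainable cracks is attainable.

{\rm(c)} A crack $\Gamma$ with $\Hn(\Gamma\setminus K_h)\to0$ is attainable. If $\Hn(\Gamma\triangle K_h)\to0$, then $K_h\leadsto\Gamma$.

{\rm(d)} Every sequence of cracks with bounded area has a subsequence such that $K_h\leadsto K$ for some crack $K$.
\end{lemma}

\begin{proof}
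(a) If $H$ is closed, apply Ambrosio's theorem to $z_h$ in $\Om'\setminus H$ and let $\e\to0$. If $H$ is a crack, approximate it from inside by compact sets.

(b) For finite unions use \eqref{generic}. By (a) with $H=\emptyset$, a countable union has finite area, so it is approximated in area by finite unions.

(c) By (b) and rectifiability, we may assume that $\Gamma$ is a compact subset of $\partial V$, where $V$ is a Lipschitz open set and either $V=\Om$ or $V\Subset\Om$. Take $z_h=z=(\delta-\dist(\cdot,\Gamma))_+1_V$ with $\delta$ small. The second assertion follows from the first and (a).

(d) For an infinite set $I\subset\mathbb N$, (a) and (b) give a largest crack attainable along $I$. Its area $\mu(I)$ is at most $\sup_h\Hn(K_h)$, and does not decrease on passing to subsequences. Choose $I_{k+1}\subset I_k$ with $\mu(I_{k+1})\ge\sup_{I\subset I_k}\mu(I)-1/k$, and let $I_\infty$ be a diagonal subsequence. Every infinite $I\subset I_\infty$ satisfies $\mu(I)\le\mu(I_{k+1})+1/k\le\mu(I_\infty)+1/k$ for all $k$. Hence $I$ and $I_\infty$ have the same largest attainable crack.
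\end{proof}

\section{Regular pieces and their properties}
A \emph{polycube} is the interior of a finite union of closed cells of a cubic grid. Set operations between polycubes of the same grid are performed on their cells.

\begin{definition}
Let $M\ge1$. A polycube $P$ is $M$-regular if
\begin{align}
\Hn(\partial P\cap B)&\le Mr^{n-1}&&\text{for every ball $B$ of radius }r>0,\label{R1}\\
\inf_{c\in\R}\|\varphi-c\|_{L^{n'}(P)}&\le M\|\nabla\varphi\|_{L^1(P)}&&\text{for every }\varphi\in W^{1,1}(P).\label{R2}
\end{align}
\end{definition}
Both conditions are invariant under dilations. If $\varphi$ vanishes on at least half of $P$, then $\|c\|_{L^{n'}(P)}\le2\|\varphi-c\|_{L^{n'}(P)}$ for every constant $c$. Hence, for such $\varphi$,
\begin{equation}\label{R3}
\|\varphi\|_{L^{n'}(P)}\le3M\|\nabla\varphi\|_{L^1(P)}.
\end{equation}

\begin{proposition}\label{dec}
For every $\eta>0$ there is $M=M(n,\eta)$ such that every polycube $U$ can be partitioned into $M$-regular polycubes $P_j$ with
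\[
\sum_j\Per(P_j)\le(1+\eta)\Per(U).
\]
\end{proposition}

\begin{proof}
Let the cells have side $1$, and fix $\e\in(0,1/2)$ with $(1-\e)^{-2}\le1+\eta$. A \emph{box} is a cube made of cells. For disjoint polycubes $X,Y$ let $i(X,Y)$ be the number of their common faces, so that
\[
\Per(X)+\Per(Y)=\Per(X\cup Y)+2\,i(X,Y).
\]
Recall that $|X|^{1/n'}\le\Per(X)$, and that $\Per(X\cap Q)\le\Per(X)$ for every box $Q$, by convexity.

\emph{Step 1: the density bound.} Let $\kappa:=4n/\e$ and start with $U':=U$. If some box $Q$ of side $\ell$ satisfies $\Per(U'\cap Q)>\kappa\ell^{n-1}$, choose one with minimal $\ell$; necessarily $\ell\ge2$. Declare $V:=U'\cap Q$ a piece, remove it from $U'$, and repeat. When no such box is left, the remaining set is the last piece. Every piece satisfies
\begin{equation}\label{box}
\Per(V\cap Q')\le2^n\kappa\,(\ell')^{n-1}\qquad\text{for every box $Q'$ of side }\ell'.
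\end{equation}
This is clear for the last piece. For the others it follows from the minimality of $\ell$: directly if $\ell'<\ell$, and by covering $Q$ with $2^n$ smaller boxes if $\ell'\ge\ell$.

Each removal creates at most $2n\ell^{n-1}\le\frac\e2\Per(V)$ interfaces. Therefore $\sum_V\Per(V)\le\Per(U)+\e\sum_V\Per(V)$.

\emph{Step 2: a minimal partition.} Put $\Phi(X):=\Per(X)-\e|X|^{1/n'}$, so that $(1-\e)\Per\le\Phi\le\Per$. For each piece $V$, choose among the finitely many partitions of $V$ into polycubes one, $(P_j)$, which minimizes $\sum_j\Phi(P_j)$. Comparison with the trivial partition gives $(1-\e)\sum_j\Per(P_j)\le\Per(V)$. Together with Step 1, this proves the perimeter estimate.

Let $Q$ be a box of side $\ell$. Since $s\mapsto s^{1/n'}$ is subadditive,
\[
\Phi(P_j\cap Q)+\Phi(P_j\setminus Q)\le\Phi(P_j)+2\,i(P_j\cap Q,P_j\setminus Q).
\]
Sum over $j$, and compare $(P_j)$ with the partition formed by $V\cap Q$ and the sets $P_j\setminus Q$. We obtain
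\[
(1-\e)\sum_j\Per(P_j\cap Q)\le\Per(V\cap Q)+4n\ell^{n-1}.
\]
By \eqref{box}, this gives \eqref{R1} for $r\ge1$. For $r<1$, \eqref{R1} holds because the ball meets at most $2n$ hyperplanes of the grid.

\emph{Step 3: the Sobolev--Poincar\'e inequality.} Let $P=P_j$, and let $X\subset P$ be a polycube with $|X|\le|P|/2$. Splitting $P$ into $X$ and $P\setminus X$ does not lower the functional. By concavity,
\begin{equation}\label{iso}
2\,i(X,P\setminus X)\ge\e\big(|X|^{1/n'}+|P\setminus X|^{1/n'}-|P|^{1/n'}\big)\ge\e(2-2^{1/n'})|X|^{1/n'}.
\end{equation}
Given $\varphi\in W^{1,1}(P)$, let $\bar\varphi$ be equal on each cell $Q$ to the mean $\varphi_Q$, and let $c$ be a median of $\bar\varphi$. Minkowski's inequality and \eqref{iso}, applied to the level sets of $(\bar\varphi-c)_\pm$, give
\[
\|\bar\varphi-c\|_{L^{n'}(P)}\le C\sum_{Q\sim Q'}|\varphi_Q-\varphi_{Q'}|\le C\|\nabla\varphi\|_{L^1(P)},
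\]
where the sum is over pairs of cells of $P$ with a common face. The Sobolev--Poincar\'e inequality on each cell gives the same bound for $\|\varphi-\bar\varphi\|_{L^{n'}(P)}$. This proves \eqref{R2}.
\end{proof}

We now turn to Korn's inequality on regular polycubes. The first lemma describes sequences whose strain vanishes and whose full gradient is already known to be bounded.

\begin{lemma}\label{lim}
Let $B$ be a ball, $1<q<\infty$, and $v_h\in SBV^q(B;\R^n)$. Assume that $\|\nabla v_h\|_q+\Hn(J_{v_h})$ is bounded and that $e(v_h)\to0$ in $L^q$. Along a subsequence, there are a Caccioppoli partition $(S_j)$ of $B$ and skew-symmetric matrices $A_j$ such that
\[
\nabla v_h\to G:=\sum_jA_j1_{S_j}\quad\text{in }L^1(B).
\]
Moreover, for each $j$ there are rigid motions $a_j^h$ and numbers $s_h>0$ such that $\psi_h:=(1-|v_h-a_j^h|/s_h)_+$ satisfies
\[
\psi_h\to1_{S_j}\quad\text{and}\quad\nabla\psi_h\to0\qquad\text{in }L^1(B).
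\]
\end{lemma}

\begin{proof}
\emph{Step 1.} Consider a grid of side $\rho\le1$. Call a cell $Q$ good if $3Q\subset B$ and $\Hn(J_{v_h}\cap3Q)\le\tau\rho^{n-1}$. Here $\tau=\tau(n,q)$ is so small that Theorem \ref{ccs}, applied in $3Q$, gives a rigid motion $a_Q$ and a set $\omega_Q$ with $|\omega_Q|\le\rho^n/4$. At most $C\rho^{1-n}$ cells meeting $B$ are not good, and $\sum_Q|\omega_Q|\le C\rho$, with $C$ independent of $h$ and $\rho$.

If two good cells $Q,Q'$ share a face, the estimates for $a_Q$ and $a_{Q'}$ both hold on at least half of $Q$. Hence the coefficients of $a_Q-a_{Q'}$ are bounded by $C_\rho\|e(v_h)\|_q$. Group the good cells into clusters connected through faces. To each cluster assign one of its motions $a_Q$, and to the rest of $B$ assign $0$. This defines a piecewise rigid function $r_h$ on a partition with total perimeter at most $C$. Outside a set of measure at most $C\rho$, the $L^q$ norms of $v_h-r_h$ and $\nabla v_h-\nabla r_h$ are at most $C_\rho\|e(v_h)\|_q$.

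Now let $\rho=\rho_h$ tend to $0$ so slowly that $C_{\rho_h}\|e(v_h)\|_q\to0$. Along a subsequence the partitions converge to a Caccioppoli partition $(S_j)$, and we obtain rigid motions $a_j^h$ with
\[
v_h-a_j^h\to0,\qquad\nabla v_h-\nabla a_j^h\to0\qquad\text{in measure on }S_j.
\]
As $\nabla v_h$ is bounded in $L^q$, we may assume that $\nabla a_j^h\to A_j$ for every $j$. Then $\nabla v_h\to G$ in measure, hence in $L^1$. We may also assume that each difference $a_i^h-a_j^h$ either converges to a rigid motion $a_{ij}$ or diverges uniformly on $B$. After merging the pieces for which $a_{ij}=0$, we have $a_{ij}\ne0$ for $i\ne j$.

\emph{Step 2.} Fix $j$. Then $|v_h-a_j^h|$ converges in measure to a function $d:B\to[0,\infty]$, which is $0$ on $S_j$ and equals $|a_{ij}|$ or $\infty$ on $S_i$, $i\ne j$. In particular $d>0$ a.e.\ outside $S_j$. Put $\psi_{h,s}:=(1-|v_h-a_j^h|/s)_+$. Letting $h\to\infty$ and then $s\to0$, we get $\psi_{h,s}\to1_{S_j}$ in $L^1$. Furthermore,
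\begin{equation}\label{sum}
\limsup_h\int_B|\nabla\psi_{h,s}|\,dx\le\sum_i\frac{|\nabla a_{ij}|}{s}\,\big|S_i\cap\{|a_{ij}|\le s\}\big|,
\end{equation}
where the sum is over those $i$ for which $a_{ij}$ is defined and nonconstant. Each term is $O(s)$, since a nonzero skew-symmetric matrix has rank at least two.

Each term is also at most $C(n)\Per(S_i)$. Indeed, choose a unit vector $\zeta$ with $|\nabla a_{ij}\,\zeta|\ge|\nabla a_{ij}|/\sqrt n$. Every line parallel to $\zeta$ meets $\{|a_{ij}|\le s\}$ in an interval of length at most $2\sqrt n\,s/|\nabla a_{ij}|$. The lines which meet $S_i$ in positive length form a set of measure at most $\Per(S_i)$.

By dominated convergence, the right-hand side of \eqref{sum} tends to $0$ with $s$. A diagonal argument gives $s_h$.
\end{proof}

\begin{lemma}\label{loc}
Let $1<q<\infty$, $M\ge1$, and $L:=|B_1|(6nM)^n$. For every $\delta>0$ there is $C_\delta=C_\delta(n,q,M)$ with the following property. Let $P$ be $M$-regular, let $u\in W^{1,q}(P;\R^n)$, and put $F:=|\nabla u|1_P$ and $H:=|e(u)|1_P$. Then, for every ball $B$ with $|B|\le|P|/2$,
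\[
\fint_{\frac12B}\Big(F-L\fint_BF\Big)_+\le\delta\Big(\fint_BF^q\Big)^{1/q}+C_\delta\Big(\fint_BH^q\Big)^{1/q}.
\]
\end{lemma}

\begin{proof}
Suppose not. After rescaling, we find $P_h$ and $u_h$ such that $B=B_1$, $\fint_BF_h^q=1$, $H_h\to0$ in $L^q(B)$, and the left-hand side exceeds $\delta$. By \eqref{R1}, Lemma \ref{lim} applies to $v_h:=u_h1_{P_h}$. In particular $F_h\to|G|$ in $L^1(B)$. We reach a contradiction by showing that $|G|\le L\fint_B|G|$ a.e.\ in $\frac12B$.

Let $j$ be such that $A_j\ne0$ and $|S_j\cap\frac12B|>0$. Since $\nabla v_h=0$ outside $P_h$, we have $|S_j\setminus P_h|\to0$. If $\varphi$ is Lipschitz with compact support in $B$, then $\varphi\psi_h\in W^{1,1}(P_h)$ vanishes on at least half of $P_h$. Passing to the limit in \eqref{R3}, we obtain
\[
\|\varphi\|_{L^{n'}(S_j)}\le3M\int_{S_j}|\nabla\varphi|\,dx.
\]
Taking radial cut-off functions, we see that $m(r):=|S_j\cap B_r|$ satisfies $m^{1/n'}\le3Mm'$ for a.e.\ $r<1$. As $m(1/2)>0$, integration gives $|S_j|\ge(6nM)^{-n}$. Hence $|A_j|\le|S_j|^{-1}\int_B|G|\le L\fint_B|G|$.
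\end{proof}

\begin{proposition}\label{korn}
There is $C=C(n,p,M)$ such that, for every $M$-regular polycube $P$ and every $u\in W^{1,p}(P;\R^n)$,
\[
\min_{A\ \mathrm{skew}}\|\nabla u-A\|_{L^p(P)}\le C\|e(u)\|_{L^p(P)}.
\]
\end{proposition}

\begin{proof}
By scaling we may assume that $|P|=1$.

\emph{Step 1.} We prove that
\begin{equation}\label{second}
\|\nabla u\|_{L^p(P)}\le C\big(\|e(u)\|_{L^p(P)}+\|\nabla u\|_{L^1(P)}\big).
\end{equation}
Fix $q\in(1,p)$, and let $F,H,L$ be as in Lemma \ref{loc}; note that $L\ge1$. Let $\MM$ be the uncentred maximal operator on balls, and put
\[
Z:=\delta\,\MM(F^q)^{1/q}+C_\delta\,\MM(H^q)^{1/q}.
\]
In this step the constants $C$ do not depend on $\delta$.

For $t>0$, decompose the open set $O_t:=\{\MM F>t\}$ into Whitney cubes $Q$. To each of them attach a ball $B_Q$ which meets the complement of $O_t$ and satisfies $Q\subset\frac12B_Q$ and $|B_Q|\le C|Q|$. Then $\fint_{B_Q}F\le t$. Since $|O_t|\le C\|F\|_1/t$, we have $|B_Q|\le1/2$ for all $t\ge t_0$, where $t_0$ is a fixed multiple of $\|F\|_1$. Also, $F\le t$ a.e.\ outside $O_t$. For $t\ge t_0$, Lemma \ref{loc} therefore gives
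\[
\int(F-Lt)_+\,dx\le C\sum_Q|Q|\inf_QZ\le C\int_{O_t}Z\,dx.
\]
Multiply by $t^{p-2}$ and integrate over $(t_0,\infty)$. At points where $F\ge4Lt_0$, the interval $(F/4L,F/2L)$ contributes at least $F^p/C$ to the left-hand side. By H\"older's inequality and the maximal theorem,
\begin{align*}
\|F\|_p^p&\le(4Lt_0)^p+C\int Z\,(\MM F)^{p-1}\,dx\\
&\le C\|F\|_1^p+C\big(\delta\|F\|_p+C_\delta\|H\|_p\big)\|F\|_p^{p-1}.
\end{align*}
Since $\|F\|_p<\infty$, choosing $\delta$ small proves \eqref{second}.

\emph{Step 2.} We observe that $P$ has bounded diameter. Let $m(t):=|P\cap\{x_1>t\}|$. Applying \eqref{R3} to cut-off functions of $x_1$, we get $m^{1/n'}\le-3Mm'$ for a.e.\ $t$ with $m(t)\le1/2$. So $m$ vanishes within distance $3nM$ of the median value of $x_1$. The same holds for all coordinate directions and orientations. After a translation, $\overline P$ thus lies in a ball $B$ depending only on $n$ and $M$.

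If the proposition is false, there are $M$-regular $P_h\subset B$ with $|P_h|=1$, and functions $u_h$, such that
\[
\min_{A\ \mathrm{skew}}\|\nabla u_h-A\|_{L^p(P_h)}=\|\nabla u_h\|_{L^p(P_h)}=1,\qquad\|e(u_h)\|_{L^p(P_h)}\to0.
\]
By \eqref{R1} we may assume that $P_h\to P_\infty$ in $L^1$. Apply Lemma \ref{lim} to $u_h1_{P_h}$, and choose $j$ with $|S_j\cap P_\infty|>0$. Inequality \eqref{R2} for $\psi_h$ shows that $1_{S_j}$ is a.e.\ constant on $P_\infty$. Hence $P_\infty\subset S_j$, and $\|\nabla u_h-A_j\|_{L^1(P_h)}\to0$. Now \eqref{second}, applied to $u_h-A_jx$, gives $\|\nabla u_h-A_j\|_{L^p(P_h)}\to0$, a contradiction.
\end{proof}

Combining the two propositions, we obtain the piecewise Korn inequality.

\begin{theorem}\label{pk}
For every $\eta\in(0,1)$ there is $C=C(n,p,\eta)$ with the following property. Let $U\subset\R^n$ be a bounded open set with Lipschitz boundary and let $u\in GSBD^p(U)$. Then there are a Caccioppoli partition $\PP=(P_j)$ of $U$ and rigid motions $a_j$ such that $w:=u-\sum_ja_j1_{P_j}$ belongs to $GSBV^p(U;\R^n)$ and
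\begin{gather}
\Hn(\partial\PP\setminus J_u)\le\eta\big(\Hn(J_u)+\Hn(\partial U)\big),\label{pk1}\\
\|\nabla w\|_{L^p(U)}+|U|^{\frac1p-1}\|w\|_{L^{n'}(U)}\le C\|e(u)\|_{L^p(U)}.\label{pk2}
\end{gather}
\end{theorem}

\begin{proof}
Let $\Lambda:=\Hn(J_u)+\Hn(\partial U)$, and let $c$ denote dimensional constants. It is enough to prove \eqref{pk1} with $c\eta$ in place of $\eta$. We use the following consequence of the definition of $\Hn$. A compact set $X$ with $\Hn(X)<s$ lies in the interior of a finite union of closed dyadic cubes, arbitrarily small and arbitrarily close to $X$, whose perimeters sum to at most $cs$.

Choose a compact set $\Gamma\subset J_u$ with $\Hn(J_u\setminus\Gamma)<\eta\Lambda$, and let $u_k$ be given by Theorem \ref{dens}. For large $k$ we have $\Hn(J_{u_k}\setminus\Gamma)<\eta\Lambda$. Cover $\Gamma\cup\partial U$ as above by cubes of side at most $1/k$, lying within distance $1/k$ of this set, with total perimeter at most $c\Lambda$. The part of $J_{u_k}$ outside the interior of their union is compact. Cover it by a second family of cubes of side at most $1/k$, with total perimeter at most $c\eta\Lambda$. Removing both families from $U$, we obtain a polycube $U_k$ such that
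\[
\overline{U_k}\subset U\setminus J_{u_k},\qquad\Per(U_k)\le c\Lambda,\qquad|U\setminus U_k|\le c\Lambda/k.
\]

Let $(P_j^k)$ be the partition of $U_k$ given by Proposition \ref{dec}. Its interfaces inside $U_k$ have area at most $c\eta\Lambda$. Since $u_k\in W^{1,p}(U_k;\R^n)$, Proposition \ref{korn} and \eqref{R2} give rigid motions $a_j^k$ with
\begin{align*}
\|\nabla(u_k-a_j^k)\|_{L^p(P_j^k)}&\le C\|e(u_k)\|_{L^p(P_j^k)},\\
\|u_k-a_j^k\|_{L^{n'}(P_j^k)}&\le C\|\nabla(u_k-a_j^k)\|_{L^1(P_j^k)}.
\end{align*}
Summing over $j$, we see that $w_k:=\sum_j(u_k-a_j^k)1_{P_j^k}$ satisfies \eqref{pk2} with $u_k$ in place of $u$. Moreover $\Hn(J_{w_k})\le c\Lambda$.

Add the piece $U\setminus U_k$, whose volume tends to $0$, and order the pieces by volume. Along a subsequence, the partitions converge to a Caccioppoli partition $\PP$, and $w_k$ converges in measure to some $w\in GSBV^p(U;\R^n)$ satisfying \eqref{pk2}. On $P_j$ we have $a_j^k\to u-w$ in measure, so $u-w$ is a rigid motion there.

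Finally, let $V_\delta:=\{x\in U:\dist(x,\Gamma\cup\partial U)>\delta\}$. For large $k$ the first family of cubes does not meet $V_\delta$. Thus the total perimeter of the $k$-th partition in $V_\delta$ is at most $c\eta\Lambda$. By lower semicontinuity the same holds for $\PP$. Letting $\delta\to0$, we get $\Hn(\partial\PP\setminus\Gamma)\le c\eta\Lambda$.
\end{proof}

The exponent of $\nabla w$ in \eqref{pk2} cannot be raised, since $|e(u)|\le|\nabla w|$. Nor can one take $\eta=0$, since Korn's inequality fails in domains with external cusps. As the proof uses compactness, it gives no explicit value of $C$.

\section{The stability results}
Theorem \ref{pk} enters twice. It allows us to approximate competitors by $SBV^p$ functions, and it shows that the jumps of a limit displacement are seen by scalar $SBV^p$ sequences.

\begin{lemma}\label{approx}
For every $v\in\A(0)$ and $\e>0$ there is $\phi\in SBV^p(\Om';\R^n)$, vanishing in $D$, with $\|e(\phi)-e(v)\|_p\le\e$ and $\Hn(J_\phi\setminus J_v)\le\e$.
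\end{lemma}

\begin{proof}
Apply Theorem \ref{pk} in $\Om'$, with $\eta$ so small that $\Hn(\partial\PP\setminus J_v)\le\e$. The function $y:=v1_{P_1\cup\dots\cup P_N}=\sum_{j\le N}(w+a_j)1_{P_j}$ belongs to $GSBV^p$ and vanishes in $D$. Moreover $J_y\subset J_v\cup\partial\PP$, and $e(y)\to e(v)$ in $L^p$ as $N\to\infty$. Fix $N$ large and truncate the components of $y$ at a sufficiently high level.
\end{proof}

\begin{proposition}\label{clos}
Let $(v_h)\subset\A(0)$ be bounded in $GSBD^p(\Om')$. There are a subsequence and $v\in\A(0)$ such that $e(v_h)\wto e(v)$ in $L^p$ and $J_v$ is attainable for $(J_{v_h})$.
\end{proposition}

\begin{proof}
Let $(S_i)$, $b_i^h$ and $v$ be given by Theorem \ref{cc}(a). If $|S_i\cap D|>0$, then $b_i^h$ converges to a rigid motion, because $v_h=0$ in $D$. This can happen for only one index, say $i=0$, so that $D\subset S_0$. Adding the limit of $b_0^h$ to $v$ on $S_0$, we may assume that $b_0^h=0$. Then $v\in\A(0)$.

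For $\eta\in\{1/2,1/3,\dots\}$, Theorem \ref{pk} gives partitions $\PP^h=(P_j^h)$ of $\Om'$ and decompositions
\[
v_h=w_h+\sum_ja_j^h1_{P_j^h},\qquad\Hn(\partial\PP^h\setminus J_{v_h})\le C\eta,\qquad\|w_h\|_1+\|\nabla w_h\|_p\le C_\eta,
\]
with $C$ independent of $\eta$ and $h$. Pass to a diagonal subsequence along which, for each of these $\eta$, the partitions converge to a Caccioppoli partition $(P_j)$. Now fix $\eta$.

If $|P_j\cap S_i|>0$, then the rigid motions $a_j^h-b_i^h$ are bounded. Indeed, on $P_j^h\cap S_i$ they equal $(v_h-b_i^h)-w_h$, which is bounded in measure. For each $j$ this can happen for only one index $i=i(j)$, so $P_j\subset S_{i(j)}$. Given $N$, define
\[
y_h:=\sum_{j\le N}\big(v_h-b^h_{i(j)}\big)1_{P_j^h\cap\Om}=\sum_{j\le N}\big(w_h+a_j^h-b^h_{i(j)}\big)1_{P_j^h\cap\Om}.
\]
Then $y_h\in GSBV^p(\Om';\R^n)$ vanishes in $D$, the gradients $\nabla y_h$ are bounded in $L^p$, and $y_h\to y:=v1_{P_1\cup\dots\cup P_N}$ in measure.

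Let $Z_h$ be the union of the sets $P_j^h\cap D$ with $j\le N$ and $i(j)\ne0$. Since $D\subset S_0$, we have $|Z_h|\to0$. On the pieces with $j\le N$ and $i(j)=0$ we have $y_h=v_h$, also in $D$. Therefore
\[
J_{y_h}\subset J_{v_h}\cup\partial\PP^h\cup(\partial\Om\cap\partial^*Z_h).
\]
As $v_h$ has no jump in $D$, the trace inequality in the Lipschitz set $D$ gives
\[
\Hn(\partial\Om\cap\partial^*Z_h)\le C\big(\Per(Z_h;D)+|Z_h|\big)\le C\eta+o(1).
\]
Thus $\limsup_h\Hn(J_{y_h}\setminus J_{v_h})\le C\eta$. On the other hand, $\Hn$-a.e.\ point is a density point of $P_1\cup\dots\cup P_N$ for $N$ large. Hence we can choose $N$ so that $\Hn(J_v\setminus J_y)\le\eta$.

By \eqref{generic} there are $c_1,\dots,c_n\in\R$ such that $z:=\sum_kc_k\arctan y^k$ has $J_z=J_y$, where $y^k$ are the components of $y$. The functions $z_h:=\sum_kc_k\arctan y_h^k$ satisfy $z_h\wto z$ in $SBV^p(\Om')$ and $J_{z_h}\subset J_{y_h}\subset\overline\Om$. Since $\eta$ is arbitrarily small, $J_v$ is attainable.
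\end{proof}

\subsection{The general case}
We can now prove the main theorem. By Lemma \ref{att}(d), its convergence hypothesis on the cracks always holds along a subsequence.

\begin{theorem}\label{stab}
Let $n\ge2$ and $1<p<\infty$, and let $f$ satisfy \eqref{f1}--\eqref{f2}. Let $g_h\to g$ strongly in $W^{1,p}(\Om';\R^n)$, and let $(u_h,K_h)$ be unilateral minima relative to $g_h$, with $\sup_h\Hn(K_h)<\infty$ and $K_h\leadsto K$. Then there is $u$ such that $(u,K)$ is a unilateral minimum relative to $g$ and, along a subsequence,
\[
e(u_h)\wto e(u)\quad\text{in }L^p,\qquad\W(u_h)\to\W(u).
\]
If $f(x,\cdot)$ is strictly convex for a.e.\ $x$, then $e(u)$ is uniquely determined by $K$ and $g$, and the whole sequence $e(u_h)$ converges to $e(u)$ strongly in $L^p$.
\end{theorem}

\begin{proof}
\emph{Step 1: the limit displacement.} By \eqref{um} we have $\W(u_h)\le\W(g_h)$, so $v_h:=u_h-g_h$ is bounded in $GSBD^p(\Om')$. Pass to a subsequence along which $\W(u_h)$ converges and Proposition \ref{clos} holds, and set $u:=v+g\in\A(g)$. Then $e(u_h)\wto e(u)$. Since $J_{v_h}\subset K_h$, the crack $J_u=J_v$ is attainable for this subsequence of $(K_h)$. Hence $J_u\subset K$. By Theorem \ref{cc}(b),
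\begin{equation}\label{low}
\W(u)\le\lim_h\W(u_h).
\end{equation}

\emph{Step 2: minimality.} Let $w\in\A(g)$ and $\e>0$. Take $\phi$ from Lemma \ref{approx} applied to $w-g$. Take $z_h\wto z$ from the attainability of $K$, and $\phi_h$ from Theorem \ref{jt}. Along a further subsequence,
\[
\limsup_h\Hn(J_{\phi_h}\setminus K_h)\le\Hn(J_\phi\setminus J_z)+\e\le\Hn(J_w\setminus K)+3\e.
\]
The function $\phi_h+g_h$ belongs to $\A(g_h)$, and its strain converges strongly to $e(\phi+g)$. Using it in \eqref{um}, we get
\[
\lim_h\W(u_h)\le\W(\phi+g)+\Hn(J_w\setminus K)+3\e.
\]
By \eqref{f1}, $\W$ is continuous with respect to strong convergence of the strain. Letting $\e\to0$, we obtain
\[
\lim_h\W(u_h)\le\W(w)+\Hn(J_w\setminus K).
\]
Together with \eqref{low}, this proves \eqref{um} for $(u,K)$. The choice $w=u$ gives $\W(u_h)\to\W(u)$.

\emph{Step 3: the strictly convex case.} The function $u$ minimizes $\W$ on the convex set $\{w\in\A(g):J_w\subset K\}$, so its strain is unique. Put $\xi_h:=e(u_h)$ and $\xi:=e(u)$. By Step 2 and weak lower semicontinuity, the nonnegative functions
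\[
\tfrac12f(x,\xi_h)+\tfrac12f(x,\xi)-f\big(x,\tfrac12(\xi_h+\xi)\big)
\]
tend to $0$ in $L^1(\Om)$. Strict convexity gives $\xi_h\to\xi$ in measure. Then $f(x,\xi_h)\to f(x,\xi)$ in $L^1(\Om)$ by Scheff\'e's lemma, and \eqref{f1} gives $\xi_h\to\xi$ in $L^p$. By uniqueness, the whole sequence converges.
\end{proof}

\subsection{Planar cracks with a bounded number of components}
For the sequences of cracks considered in \cite{EP}, the limit can be identified geometrically.

\begin{corollary}\label{haus}
Let $n=2$. In Theorem \ref{stab}, the hypothesis $K_h\leadsto K$ can be replaced by the following one: the sets $K_h$ are compact, have at most $m$ connected components, and converge to $K$ in the Hausdorff metric.
\end{corollary}

\begin{proof}
It suffices to show that every subsequence has a further subsequence with $K_h\leadsto K$. Applying Lemma \ref{att}(a) to closed neighbourhoods of $K$, we see that every attainable crack lies in $K$. It remains to attain $K$.

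A continuum of length at most $\lambda$ is the image of a $2\lambda$-Lipschitz curve defined on $[0,1]$ (see \cite[Chapter 3]{Fa}). Along a subsequence, $K_h$ is therefore the union of at most $m$ equi-Lipschitz curves which converge uniformly, and $K$ is the union of their limits. Let $\gamma_h\to\gamma$ be one of these curves. For rational $0\le a<b\le1$ and $\delta>0$, let $\Gamma$ be the set of points which have exactly one preimage under $\gamma$ in $[a,b]$ and whose distance from $\{\gamma(a),\gamma(b)\}$ exceeds $\delta$. By the area formula, $\mathcal H^1$-a.e.\ point of $\gamma([0,1])$ has finitely many preimages, and so belongs to one of these countably many sets. By Lemma \ref{att}(b), we only need to attain $\Gamma$.

Identify $\R^2$ with $\mathbb C$ and consider the angle function
\[
\omega_h(x):=\operatorname{Im}\int_a^b\frac{\gamma_h'(t)}{\gamma_h(t)-x}\,dt.
\]
Define $\omega$ from $\gamma$ in the same way; then $\omega_h\to\omega$ a.e. These functions are locally $SBV$, with
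\[
|\nabla\omega_h(x)|\le|x-\gamma_h(a)|^{-1}+|x-\gamma_h(b)|^{-1},
\]
and they jump along the corresponding curve by $2\pi$ times its signed multiplicity. Thus $J_{\omega_h}\subset K_h$ and $\Gamma\subset J_\omega$. Let $\varphi:=(\dist(\cdot,\{\gamma(a),\gamma(b)\})-\delta)_+$. For large $h$, the functions $z_h:=\varphi\arctan\omega_h$ have uniformly bounded gradients in $\Om'$, and they show that $\Gamma$ is attainable.
\end{proof}

\subsection{Quasi-static evolution}
The last result was proved in \cite{FS} for $n=2$ and quadratic $f$. It includes the Lam\'e energy in dimension three.

\begin{theorem}\label{evol}
Let $n\ge2$ and $1<p<\infty$. Let $f$ satisfy \eqref{f1}, with $f(x,\cdot)$ strictly convex and of class $C^1$. Let $g\in W^{1,1}(0,T;W^{1,p}(\Om';\R^n))$, and let $(u_0,K_0)$ be a unilateral minimum relative to $g(0)$. Then there is a map $t\mapsto(u(t),K(t))$ on $[0,T]$, starting from $(u_0,K_0)$, such that:

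{\rm(a)} $K(s)\subset K(t)$ for $s\le t$;

{\rm(b)} $(u(t),K(t))$ is a unilateral minimum relative to $g(t)$ for every $t$;

{\rm(c)} for every $t$,
\[
E(u(t),K(t))=E(u_0,K_0)+\int_0^t\!\!\int_\Om f_\xi(x,e(u(\tau))):e(\dot g(\tau))\,dx\,d\tau.
\]
\end{theorem}

\begin{proof}
Put $\Pi(v,\tau):=\int_\Om f_\xi(x,e(v)):e(\dot g(\tau))\,dx$. Convexity and \eqref{f1} give $|f_\xi|\le C(1+|\xi|^{p-1})$. Hence $\Pi$ is continuous with respect to $e(v)\in L^p$, and it is dominated by $C\|e(\dot g(\tau))\|_p$ on bounded sets of strains. For all $s,t$,
\begin{equation}\label{chain}
\W(v+g(t)-g(s))-\W(v)=\int_s^t\Pi(v+g(\tau)-g(s),\tau)\,d\tau.
\end{equation}

\emph{Step 1: discretization.} Let $t_i:=iT/h$ and $(u^0,K^0):=(u_0,K_0)$. Let $u^i$ minimize $\W(v)+\Hn(J_v\setminus K^{i-1})$ on $\A(g(t_i))$, and put $K^i:=K^{i-1}\cup J_{u^i}$. A minimizer exists by Proposition \ref{clos}, Theorem \ref{cc}(b) and Lemma \ref{att}(a). The pair $(u^i,K^i)$ is a unilateral minimum relative to $g(t_i)$, so the strains are uniformly bounded in $L^p$.

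Let $s_h(t)$ be the largest $t_i\le t$, and let $(u_h(t),K_h(t))$ be the corresponding pair. Compare $u^i$ with $u^{i-1}+g(t_i)-g(t_{i-1})$, use \eqref{chain}, and sum. This gives
\begin{equation}\label{disc}
E(u_h(t),K_h(t))\le E(u_0,K_0)+\int_0^{s_h(t)}\Pi\big(u_h(\tau)+g(\tau)-g(s_h(\tau)),\tau\big)\,d\tau.
\end{equation}
In particular, the cracks have uniformly bounded area.

\emph{Step 2: the limit.} By Lemma \ref{att}(d), along a subsequence $K_h(t)\leadsto K(t)$ for all $t$ in a countable dense set $I$ containing $0$ and $T$. These limits increase with $t$, and $K(0)=K_0$ by Lemma \ref{att}(c). For all but countably many $t$, the sets
\[
K^-(t):=\bigcup_{s\in I,\,s<t}K(s),\qquad K^+(t):=\bigcap_{s\in I,\,s>t}K(s)
\]
coincide. The first is attainable for $(K_h(t))$, and the second contains every crack attainable for a subsequence. Hence $K_h(t)\leadsto K^-(t)$ at these times. A further diagonal extraction gives $K_h(t)\leadsto K(t)$ for every $t$, and (a) holds.

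Theorem \ref{stab} provides $u(t)$ satisfying (b), with $e(u_h(t))\to e(u(t))$ strongly in $L^p$; we may take $u(0)=u_0$. By Lemma \ref{att}(a) and dominated convergence, \eqref{disc} gives the inequality ``$\le$'' in (c).

\emph{Step 3: the opposite inequality.} Let $\tau$ be a continuity point of the monotone function $\Hn(K(\cdot))$. If $\tau_k\to\tau$, then $K(\tau_k)\leadsto K(\tau)$ by Lemma \ref{att}(c). So $e(u(\tau_k))\to e(u(\tau))$ in $L^p$ by Theorem \ref{stab}. Thus $e(u(\cdot))$ is continuous outside a countable set.

For $s<s'$, test (b) at time $s$ with $u(s')+g(s)-g(s')$. By (a) and \eqref{chain},
\[
E(u(s'),K(s'))-E(u(s),K(s))\ge\int_s^{s'}\Pi\big(u(s')+g(\tau)-g(s'),\tau\big)\,d\tau.
\]
Sum over a subdivision of $[0,t]$ and let its mesh tend to $0$. Dominated convergence gives ``$\ge$'' in (c).
\end{proof}

\end{document}
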